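\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\ZR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ZT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\Id}{\mathbf 1}
\newcommand{\BR}{\mathrm{Br}}

\begin{document}

\title{Sharp weighted restriction estimates in $\mathbb R^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
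We find all pairs $(p,q)$ for which the extension operator of every smooth curved arc maps $L^p$ to $L^q(X)$, with an $R^\e$ loss, for all $t$-dimensional Katz--Tao sets $X\subset B_R(0)$. The critical exponent is $q=6t/(t+1)$. We also prove the conjectured broad $L^2$ estimate with exponent $1/6$, and we obtain decay rates for the $L^p$-means of Fourier transforms of Frostman measures that are sharp for the parabola for all $1\le p\le2$.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we determine the optimal range of exponents in the weighted restriction estimate of Cao, Guo, Li and Wang \cite{CGLW}. The argument also gives sharp bounds for the broad extension operator and for Fourier transforms of fractal measures.

\subsection{Overview}

Let $S\subset\ZR^2$ be a smooth compact curve whose curvature never vanishes, let $\si_S$ be its arclength measure, and put
\[
E_Sf(x)=\int_Se^{2\pi ix\cdot\xi}f(\xi)\,d\si_S(\xi).
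\]
We call $X\subset B_R(0)$ a {\bf Katz--Tao $t$-set} if it is a union of unit balls, of which $O(r^t)$ meet any given ball of radius $r\ge1$. This is the hypothesis of \cite{CGLW}. Write
\[
q_t=\frac{6t}{t+1},\qquad m_t=\min\{2t,t+1\}.
\]

\begin{theorem}\label{main}
Let $0\le t\le2$ and $1\le p\le\infty$. If
\begin{equation}\label{range}
q\ge\max\{2,\ q_t,\ p',\ m_tp'\},
\end{equation}
then for every $\e>0$ and every Katz--Tao $t$-set $X\subset B_R(0)$,
\[
\|E_Sf\|_{L^q(X)}\lesssim_\e R^\e\|f\|_{L^p(S)}.
\]
For the parabola, \eqref{range} is necessary whenever $t>0$. If $0<t\le1/2$ or $t\in\{1,2\}$, it is necessary for every $S$.
\end{theorem}

The main theorem of \cite{CGLW} has $\max\{\frac{6t+12}{6-t},\frac{18t}{t+4}\}$ in place of $\max\{2,q_t\}$, which is larger for every $t>0$, and it assumes $2\le p\le q$. At $t=1$ the exponent $18/5$ is due to Wu \cite{Wu}, and the more recent broad estimate of Zhao and Zhao \cite{ZZ} corresponds to $31/9$. Theorem \ref{main} gives $3$. For the case $p=2$, see Shayya \cite{Shayya} and Gan, Liu and Wu \cite{GLW}.

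Our second result concerns the question of Wolff \cite{Wolff} on $L^p$-means.

\begin{theorem}\label{decay}
Let $1/2\le t\le2$ and $1\le p\le2$. If $\mu$ is a probability measure on $B_1(0)$ with $\mu(B_r(x))\lesssim r^t$ for all $x$ and $r$, then
\[
\|\widehat\mu(R\,\cdot)\|_{L^p(S)}\lesssim_\e R^{-d_t(p)+\e},\qquad
d_t(p)=\min\Big\{\frac{t+1}6,\ \frac12-\frac{\min\{1,2-t\}}{2p'}\Big\}.
\]
The exponent is sharp for the parabola. It is sharp for every $S$, and in particular for the circle, when $p\ge\max\{\frac32,\frac3{t+1}\}$.
\end{theorem}

For $t=1$ we thus get the rate $1/(2p)$ for $3/2\le p\le2$, where \cite{Wu} has $9/5\le p\le2$, and the rate $1/3$ for $p=1$. Other values of $t$ were considered in \cite{CGL,CGLW}.

The papers \cite{Wu,CGLW,ZZ} are based on estimates for the broad operator. Cover $S$ by boundedly overlapping arcs $\om$ of length $K^{-1}$, and let $\BR_AE_Sf(x)$ be the $A$-th largest of the numbers $|E_S(f\Id_\om)(x)|$.

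\begin{theorem}\label{broad}
Let $1/2\le t<2$, $\e'>0$ and $R^{\e'}\le A\le K$. There is $C=C(t)$ such that, for every Katz--Tao $t$-set $X\subset B_R(0)$,
\[
\|\BR_AE_Sf\|_{L^2(X)}\lesssim_{\e,\e'}K^CR^{\e}R^{\frac{2t-1}6}\|f\|_2 .
\]
If $t\le1$, then moreover
\begin{equation}\label{broadX}
\|\BR_AE_Sf\|_{L^2(X)}\lesssim_{\e,\e'}K^CR^\e|X|^{\frac{2t-1}{6t}}\|f\|_2 .
\end{equation}
\end{theorem}

Both exponents are attained by the examples for the parabola in \cite{Wu,CGLW}. At $t=1$ the exponent in \eqref{broadX} is $1/6$. It improves on $2/9$ from \cite{Wu} and $13/62$ from \cite{ZZ}, and it proves \cite[Conjecture 1.5]{ZZ}. We also show that \eqref{broadX} is false for $3/2<t<2$.

As in \cite{Wu}, the two deep inputs are refined decoupling \cite{GIOW} and the two-ends Furstenberg estimate of Wang and Wu \cite{WW}, which rests on \cite{OS,RW}. We first pass to measures that obey a Katz--Tao condition on rectangles. A condition of this kind appears in the incidence theory of Demeter and O'Regan \cite{DO}. To prove the sharp $L^2$ bound for such measures, we apply the Furstenberg estimate to the family of wave packets, rather than to $X$, down to the scale at which that family becomes very dense. Below this scale we use the high-low method of \cite{GSW} and refined decoupling. The choice of scales is modeled on the dichotomy in \cite[Theorem 5.4]{DW}. The parts of the wave packets that we discard are small in a norm of Bourgain's type \cite{Bourgain}, so they can be absorbed. A second induction, which uses the Furstenberg estimate in dual form, replaces the power of $R$ by a power of the mass. The removal of heavy tubes at many scales is in the spirit of \cite{GIOW,GLW}.

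\subsection{Structure of the article}

Section \ref{prelim} contains the tools, and reduces the estimates in Theorems \ref{main} and \ref{broad} to Theorem \ref{core}. The two parts of that theorem are proved in Sections \ref{L2} and \ref{Lq}. Section \ref{decaysec} proves the decay estimate, and Section \ref{examples} gives the examples.

\subsection{Notation}

We write $e(z)=e^{2\pi iz}$ and $a_+=\max\{a,0\}$, and $p'$ is the exponent conjugate to $p$. The notation $A\lessapprox B$ means $A\lesssim_\eta R^\eta B$ for all $\eta>0$. Exponents denoted by $C$ may depend on $t$, but never on the small parameters. We take $R$ large in terms of all fixed parameters. All scales are powers of $2$. The family of dyadic intervals of length $K^{-1}$ in $[0,1)$ is $\cD_K$, and $f_I=f\Id_I$. Measures are positive and finite with bounded support, and $\|\mu\|$ is the total mass.

\section{Preliminaries}\label{prelim}

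Cutting $S$ into arcs and changing variables, we replace $E_S$ by
\[
Ef(x)=\int e(\phi_x(\xi))f(\xi)\,d\xi,\qquad\phi_x(\xi)=x_1\xi+x_2\Phi(\xi).
\]
Here $f$ is supported in $[0,1]$, and $\Phi\in C^\infty(\ZR)$ satisfies
\begin{equation}\label{phase}
\Phi(0)=\Phi'(0)=0,\qquad\Phi''\ge C_2^{-1},\qquad|\Phi^{(k)}|\le C_k\quad(k\ge2).
\end{equation}
All estimates and induction hypotheses are uniform over this class.

\begin{definition}
For $\xi\in[0,1)$ let $\pi_\xi(x)=x_1+\Phi'(\xi)x_2$. A {\bf $(w,l,\xi)$-box} is a set $\{x:\pi_\xi(x)\in I,\ x_2\in I'\}$, where $I,I'$ are intervals of lengths $w,l$. A measure $\mu$ is {\bf $(t,\rho)$-admissible} if it is carried by a horizontal strip of height $\rho$, and
\[
\mu(B)\le(wl)^{t/2}\quad\text{for every $(w,l,\xi)$-box $B$ with $1\le w\le l\le\rho$.}
\]
\end{definition}

Squares are boxes with $\xi=0$. Admissibility is adapted to parabolic rescaling. For $\tau=[c,c+K^{-1})\in\cD_K$ put
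\[
g_\tau(\xi)=f_\tau(c+\xi/K),\qquad L_\tau x=(\pi_c(x)/K,\ x_2/K^2).
\]
Then
\begin{equation}\label{rescale}
|Ef_\tau(x)|=K^{-1}|Eg_\tau(L_\tau x)|,\qquad\|g_\tau\|_p=K^{1/p}\|f_\tau\|_p,
\end{equation}
where the phase on the right is $K^2(\Phi(c+\xi/K)-\Phi(c)-\Phi'(c)\xi/K)$. It again satisfies \eqref{phase}. The preimage under $L_\tau$ of a $(w,l,\xi)$-box is a $(Kw,K^2l,c+\xi/K)$-box. Suppose that $\nu$ is carried by a strip of height $\rho$, and that $\nu(B)\le a(wl)^{t/2}$ for all $(w,l,\xi)$-boxes with $\xi\in\tau$, $K\le w\le l/K$ and $l\le\max\{\rho,K^2\}$. It follows that
\begin{equation}\label{rescalemeasure}
(aK^{3t/2})^{-1}(L_\tau)_*\nu\quad\text{is $(t,\max\{1,\rho/K^2\})$-admissible.}
\end{equation}

If $\mu$ is carried by a strip of height $\rho\ge1$ and every $\rho$-square has mass at most $m$, then
\begin{equation}\label{trivial}
\int|Ef|^2\,d\mu\lesssim m\|f\|_2^2 .
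\end{equation}
This follows from Schur's test: with a smooth frequency cutoff, the kernel of $EE^*$ is bounded, and it is $O(|x_1|^{-2})$ when $|x_1|\gg\rho\ge|x_2|$.

\subsection{Wave Packet Decomposition and Refined Decoupling}

Let $D=R^{\e_0}$, where $\e_0>0$ is as small as we wish. We use the standard decomposition $f=\sum_Tf_T$ at scale $R$. The tubes are
\[
T=\{x:|\pi_{c_T}(x)-v_T|\le DR^{1/2},\ |x_2|\le2R\},
\]
where $c_T\in[0,1)$ and $v_T\in\ZR$ run over grids of spacing $R^{-1/2}$ and $R^{1/2}$. The function $f_T$ is supported within $O(R^{-1/2})$ of $c_T$. In the strip $|x_2|\le2R$, the function $Ef_T$ decays rapidly outside $T$. We omit errors of size $O_N(R^{-N})\|f\|_2$. For any family $\ZT$ of tubes, $f_\ZT=\sum_{T\in\ZT}f_T$ satisfies $\|f_\ZT\|_2^2\lesssim\sum_{T\in\ZT}\|f_T\|_2^2\lesssim\|f\|_2^2$. Plancherel's theorem on horizontal lines then gives, for a box $B$ of height $r$ in this strip,
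\begin{equation}\label{energy}
\int_B|Ef_\ZT|^2\lesssim r\sum_{T\in\ZT,\ T\cap B\ne\emptyset}\|f_T\|_2^2 .
\end{equation}
Since each wave packet has $L^6$ norm $O(\|f_T\|_2)$, refined decoupling takes the following form.

\begin{theorem}[{\cite[Theorem 4.2]{GIOW}}]\label{dec}
Suppose that $\|f_T\|_2\sim1$ for $T\in\ZT$. Let $Y\subset[-2R,2R]^2$ be a union of $R^{1/2}$-squares, each meeting at most $M$ tubes of $\ZT$. Then
\[
\int_Y|Ef_\ZT|^6\lessapprox D^CM^2\,\#\ZT .
\]
\end{theorem}

\subsection{Two-ends Furstenberg Estimates}

\begin{theorem}[{\cite[Theorem 1.5]{WW}}]\label{WWthm}
Let $0<u<2$ and $0<\e_2<\e_1<1$. Let $\mathcal L$ be a family of lines whose dual points are $\de$-separated, with $O((r/\de)^u)$ of them in any ball of radius $r\in[\de,1]$. For $\ell\in\mathcal L$, let $Y(\ell)\subset B_1(0)$ be a union of $\de$-balls in the $\de$-neighborhood of $\ell$. Suppose that $|Y(\ell)|\ge\la\de$, and that for all $x$ and all $r\in[\de,1]$,
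\[
|Y(\ell)\cap B_{\de^{\e_1}}(x)|\lesssim\de^{\e_2}|Y(\ell)|,\qquad
|Y(\ell)\cap B_r(x)|\le G\de^2(r/\de)^{\min\{u,2-u\}} .
\]
Then for every $\e>0$,
\[
\Big|\bigcup_{\ell\in\mathcal L}Y(\ell)\Big|\gtrsim_{\e,\e_1,\e_2,u}\de^{\e+u\e_1/2}\la^{1/2}\de^{(u-1)/2}G^{-1/2}\sum_{\ell\in\mathcal L}|Y(\ell)| .
\]
\end{theorem}

We use this theorem only through the next lemma. It says that all boxes become light once a small set of directions is discarded at each point.

\begin{lemma}\label{select}
Let $0<\si\le u\le2-\si$ and $\e'>0$. Let
\[
R^{\e'}\le A\le K_0\le K\le R^{100},\qquad0<M\le K,\qquad1\le r\le\rho\le R^{100}.
\]
Suppose that $\mu(Q)\le l^u$ for every dyadic square $Q$ of side $l\in[r,\rho]$. Then there are families of intervals $\cE(x)$ and $\cI(x)$, depending only on the dyadic $r$-square that contains $x$, with the following properties.
\begin{enumerate}
\item[(a)] $\cE(x)\subset\cD_{K_0}$ and $\#\cE(x)\le A$.
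\item[(b)] $\cI(x)$ consists of disjoint dyadic intervals with lengths in $[K^{-1},K_0^{-1}]$. For every dyadic interval $J_0$ with $|J_0|\le K_0^{-1}$,
\[
\sum_{J\in\cI(x),\,J\subset J_0}|J|^\si\le\min\big\{C(\log R)^2|J_0|^\si,\ \tfrac18MK^{-\si}\big\}.
\]
\item[(c)] Call $\tau\in\cD_K$ {\bf good} at $x$ if it lies in no interval of $\cE(x)\cup\cI(x)$. For every $(w,l,\xi)$-box $B$ with $\xi\in\tau$, $w\ge r$ and $Kw\le l\le\rho$,
\[
\mu\{x\in B:\tau\text{ is good at }x\}\le K_0^CM^{-1/2}(wl)^{u/2}.
\]
\end{enumerate}
The constant $C$ is absolute.
\end{lemma}

\begin{proof}
When $M=1$, property (b) forces $\cI(x)=\emptyset$, so this case implies the case $M<1$. Assume $M\ge1$. Give each dyadic interval $J$ with $K^{-1}\le|J|\le K_0^{-1}$ the capacity
\[
c(J)=\lceil\min\{(K|J|)^\si,M\}\rceil,
\]
and put $N=\lceil A^{1/2}M\rceil$.

Fix $w,l$ as in (c), and a dyadic $l$-square $Q$. Put $\de=w/l$ and $W=K_0^{20}M^{-1/2}(wl)^{u/2}$. For $\xi\in\de\ZZ\cap[0,1)$ and $k\in\ZZ$, consider the set of dyadic $w$-squares in $Q$ whose centers are mapped by $\pi_\xi$ into $[kw,(k+1)w)$. We call it a \emph{row} of direction $\xi$.

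Each $w$-square $P\subset Q$ keeps a list $\Xi_P$ of directions, which is empty at first. An interval $J$ is \emph{full} for $P$ if $\#(\Xi_P\cap J)=c(J)$. The square $P$ is \emph{finished} if $\#\Xi_P=N$. It \emph{accepts} $\xi$ if it is unfinished and $\xi$ lies in no full interval. While there is a row in which the squares accepting its direction have total mass greater than $W$, we select that row and add its direction to the lists of those squares. Intervals of length $K^{-1}$ have capacity $1$, so no direction is added twice, and the process stops. The number $n$ of selected rows satisfies
\begin{equation}\label{rowsupper}
nW\le N\mu(Q).
\end{equation}

Let $Q_1$ be the union of the finished squares. We claim that
\begin{equation}\label{rowslower}
n\ge K_0^{-15}N^{3/2}(wl)^{-u/2}\mu(Q_1).
\end{equation}
Take a maximal family $\cP$ of finished squares with at most $\lceil(l'/w)^u\rceil$ members in each dyadic square of side $l'\in[w,l]$. The maximal dyadic squares in which equality holds cover $Q_1$. Hence $\mu(Q_1)\le w^u\#\cP$, and it suffices to show $n\ge K_0^{-15}N^{3/2}\de^{u/2}\#\cP$. We may assume $\cP\ne\emptyset$. If $\de\ge K_0^{-4}$ the bound is trivial, because $n\ge1$, $N\le\de^{-1}$ and $\#\cP\le\de^{-2}$.

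Otherwise, rescale $Q$ to the unit square. To the center $z$ of $P\in\cP$ attach the line $\{(a,z_1+az_2):a\in\ZR\}$, shaded by the $\de$-balls centered at $(\Phi'(\xi),\pi_\xi(z))$ for $\xi\in\Xi_P$. The union of the shadings has area $O(n\de^2)$. After a fixed dilation, the capacities allow us to apply Theorem \ref{WWthm} with $\la\sim N\de$, $G\sim K_0$, $\e_2=\e'/400$, and with $\e_1$ a power of $2$ such that $K_0^{-2}\le\de^{\e_1}\le K_0^{-1}$. Only finitely many values of $\e_1$ occur. We get $n\gtrapprox K_0^{-3}N^{3/2}\de^{u/2}\#\cP$, which proves \eqref{rowslower}.

By \eqref{rowsupper} and \eqref{rowslower}, $\mu(Q_1)\le\mu(Q)/2$. For each unfinished square, record its maximal full intervals. Then start again, with empty lists, using only the squares in $Q_1$. After $O(\log R)$ rounds the remaining squares have total mass at most $W$, and for them we record nothing. Each square now has a family of disjoint recorded intervals, of total capacity less than $N$. Those inside an interval $J_0$ have total capacity at most $c(J_0)$. In every row, the squares whose recorded intervals miss the direction of the row have mass $O(W\log R)$.

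Do this for all $Q$ and all $O((\log R)^2)$ pairs $(w,l)$. Collect the intervals recorded for the squares containing $x$. Let $\cE(x)$ consist of the $\om\in\cD_{K_0}$ in which the collected intervals have total capacity greater than $M/8$. Then (a) holds. Let $\cI(x)$ consist of the maximal collected intervals outside $\bigcup\cE(x)$. These satisfy $c(J)<M$, and hence $c(J)\ge(K|J|)^\si$. This gives (b). Finally, a box as in (c) is covered by $O(1)$ rows with directions in $\tau$.
\end{proof}

\subsection{Broad--Narrow Argument}

The following estimates for admissible measures are the core of the paper.

\begin{theorem}\label{core}
Let $\mu$ be $(t,\rho)$-admissible, with $1\le\rho\le R$.
\begin{enumerate}
\item[(i)] If $0<t<2$, then $\int|Ef|^2\,d\mu\lesssim_\e\rho^{(2t-1)_+/3+\e}\|f\|_2^2$.
\item[(ii)] If $1/2\le t<2$ and $\|\mu\|\le R^2$, then $\|Ef\|_{L^{q_t}(\mu)}\lessapprox\|f\|_{p_t}$, where $p_t=\max\{2,\frac4{3-t}\}$.
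\end{enumerate}
\end{theorem}

We pass from boxes to balls by the method of Bourgain and Guth \cite{BG}.

\begin{lemma}\label{transfer}
Let $0<t<2$, $2\le p\le q<\infty$ and $b\ge0$. Suppose that
\begin{equation}\label{generic}
\int|Ef|^q\,d\mu\lessapprox\rho^b\|f\|_p^q
\end{equation}
for all $\rho\le R$ and all $(t,\rho)$-admissible $\mu$ with $\|\mu\|\le R^2$. Let $\nu$ be carried by a strip of height $\rho\le R$, with $\|\nu\|\le R^2$ and $\nu(Q)\le l^t$ for all dyadic squares $Q$ of side $l\in[1,\rho]$.
\begin{enumerate}
\item[(a)] If $R^{\e'}\le A\le K_0\le\rho^{1/2}$, there are sets $\cE(x)\subset\cD_{K_0}$, independent of $f$, with $\#\cE(x)\le A$ and
\[
\int\sum_{\om\in\cD_{K_0}\setminus\cE(x)}|Ef_\om(x)|^q\,d\nu(x)\lessapprox K_0^C\rho^b\|f\|_p^q .
\]
\item[(b)] If $m_t\le q/p'+2b$, then \eqref{generic} holds for $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Lemma \ref{select} with $u=t$, $\si=\min\{t,2-t\}$, $K=K_0$ and $M=r=1$. Then apply \eqref{rescale}, \eqref{rescalemeasure} and \eqref{generic} to the restriction of $\nu$ to $\{x:\om\notin\cE(x)\}$, for each $\om$.

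For (b), let $\cK(\rho)\rho^b$ be the best constant for such measures $\nu$. Take $K_0\sim R^{\e^2}$ and $A=R^{\e^3}$. We have
\begin{equation}\label{bn}
|Ef(x)|\le\#\cE(x)\max_\om|Ef_\om(x)|+K_0\max_{\om\notin\cE(x)}|Ef_\om(x)| .
\end{equation}
The preimage of an $l$-square under $L_\om$ is covered by $O(1)$ squares of side $K_0^2l$, and also by $O(K_0)$ squares of side $K_0l$. So its mass is $O(K_0^{m_t}l^t)$ for $l\le\rho/K_0^2$. By \eqref{rescale}, part (a) and $p\le q$,
\[
\cK(\rho)\lessapprox K_0^{q+C}+A^qK_0^{m_t-q/p'-2b}\,\cK(\rho/K_0^2).
\]
We iterate $O(\e^{-2})$ times, and use \eqref{trivial} once $\rho<K_0^2$. This gives $\cK(\rho)\lesssim R^{O(\e)}$.
\end{proof}

\begin{proof}[Proof of the estimates in Theorems \ref{main} and \ref{broad}]
Let $1/2\le t<2$ and $q=q_t$, and define $p$ by $q/p'=m_t$. One checks that
\[
\max\{q_t/2,\ 3t/2\}\le m_t\le q_t-1,
\]
which says that $p_t\le p\le q$. Theorem \ref{core}(ii) and Lemma \ref{transfer}(b), with $b=0$ and $d\nu=c\Id_X\,dx$, give Theorem \ref{main} at this pair. Interpolation with the $L^1\to L^\infty$ bound, followed by H\"older's inequality on $S$, gives all of \eqref{range}. The case $t<1/2$ is contained in the case $t=1/2$. The case $t=2$ is the classical planar restriction theorem \cite{Zygmund}.

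For Theorem \ref{broad} we may assume $K\le R^{1/4}$. Use Lemma \ref{transfer}(a) with $K_0\sim K$ and with $A^{1/2}$ in place of $A$. Among any $A$ arcs, one avoids $\bigcup\cE(x)$. Apply the lemma to the restriction of $f$ to each arc. Theorem \ref{core}(i) then gives the first estimate. If $t\le1$, Theorem \ref{core}(ii) gives $\|\BR_AE_Sf\|_{L^{q_t}(X)}\lessapprox K^C\|f\|_2$, and \eqref{broadX} follows from H\"older's inequality.
\end{proof}

\section{\texorpdfstring{$L^2$}{L2} estimates for admissible measures}\label{L2}

In this section we prove Theorem \ref{core}(i). Admissibility weakens as $t$ increases, so we may assume $1/2<t<2$. Put $\beta=(2t-1)/3\in(0,1)$. Then
\begin{equation}\label{betafacts}
t-\tfrac{1+\beta}2=\beta,\qquad\tfrac{3t}4-\tfrac12\le\beta\le\tfrac t2 .
\end{equation}
Call an exponent $b\ge\beta$ \emph{valid} if $\int|Ef|^2\,d\mu\lesssim\rho^b\|f\|_2^2$ for all $\rho$ and all $(t,\rho)$-admissible $\mu$. By \eqref{trivial}, $b=t$ is valid. The theorem follows by iterating the next statement.

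\begin{proposition}\label{improve}
Let $1/\e$ be a large integer, and put $\eta=\beta\e^2/2$. If $b$ is valid, then so is $\max\{\beta+C\e,\ b-\eta/2\}$.
\end{proposition}

\subsection{Two lemmas}

\begin{lemma}\label{thick}
Let $b$ be valid, let $\mu$ be $(t,R)$-admissible, and let $1\le r\le R$. Suppose that $\widehat F$ is supported where $|\xi_2-\Phi(\xi_1)|\lesssim D^2/r$ and $\operatorname{dist}(\xi_1,[0,1])\lesssim Dr^{-1/2}$. Then
\[
\int|F|^2\,d\mu\lesssim D^Cr^{b-1}\|F\|_2^2 .
\]
\end{lemma}

\begin{proof}
The part of $F$ with $\xi_1<0$ has Fourier support in a $D^C$-dilate of the dual of a box of dimensions about $r^{1/2}\times r$. Such boxes have mass $O(r^{3t/4})$. By the locally constant property, this part contributes $O(D^Cr^{3t/4-3/2}\|F\|_2^2)$, which is acceptable by \eqref{betafacts}. The same holds for $\xi_1>1$.

For the remaining part, fix a Schwartz function $\psi$ with $|\psi|\ge1$ on $[0,1]$ and $\widehat\psi$ compactly supported. For $j\in\ZZ$, foliate the frequency space by vertical translates of the curve to write
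\[
F(x)\psi(x_2/r-j)=\int_{|v|\lesssim D^2/r}e(x_2v)Eg_{j,v}(x)\,dv .
\]
Here $\sum_j\int\|g_{j,v}\|_2^2\,dv\lesssim\|F\|_2^2$. Now use the Cauchy--Schwarz inequality in $v$ and the validity of $b$ on the strip $jr\le x_2<(j+1)r$.
\end{proof}

The second lemma is a high-low estimate. For $z\in\ZR^2$ let $\ell_z$ be the line $\{(x,y):x=z_1+yz_2\}$.

\begin{lemma}\label{heavy}
Let $0<\de\le1$ and $H\ge2$. Let $Z\subset[-1,1]^2$ have at most $n$ points, with at most $n\De^{2-\beta}$ in any ball of radius $\De\ge\de$. Put
\[
N_\De(x,y)=\#\{z\in Z:|x-z_1-yz_2|\le\De\}.
\]
Then $\{P\in\ZR\times[0,1):N_\de(P)\ge H\de^{1-\e}n\}$ is covered by dyadic squares $Q$ that meet it, with sides $\De_Q\in[\de,1]$, such that
\[
\sum_Q\De_Q^\beta\,\#\{z\in Z:\ell_z\cap10Q\ne\emptyset\}\lesssim_\e H^{-1}\#Z .
\]
\end{lemma}

\begin{proof}
Put $U_\De=N_\De/\De$, and fix a large dyadic constant $C_1=C_1(\e)$. We first show that
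\begin{equation}\label{highlow}
\int_{\ZR\times[0,1]}|U_{3\De}-U_{C_1\De}|^2\lesssim\De^{1-\beta}n\,\#Z\qquad(\de\le\De\le1).
\end{equation}
The difference equals $\sum_z\De^{-1}\psi((x-z_1-yz_2)/\De)$, where $\psi$ is bounded, even, compactly supported, and has mean zero. Insert a smooth cutoff $\chi(y)\ge\Id_{[0,1]}(y)$ and expand the square. A pair with $z-z'=\zeta$ contributes
\[
\De^{-1}\int(\psi*\psi)\big((\zeta_1+y\zeta_2)/\De\big)\chi(y)\,dy .
\]
This vanishes unless $|\zeta_1|\lesssim\De+|\zeta_2|$. Since $\psi*\psi$ is the second derivative of a compactly supported function, two integrations by parts bound it by $O(\De^{-1}(1+|\zeta|/\De)^{-3})$. Summing over pairs gives \eqref{highlow}.

Given $P$ in the set, choose a dyadic $\De\ge\de$ that maximizes $\De^\e U_\De(P)$, and put $a=U_\De(P)$. Then $a\ge H\De^{-\e}n$, which forces $\De<1$. Let $Q$ be the dyadic $\De$-square containing $P$. On $Q$ we have $U_{3\De}\ge a/3$ and
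\[
U_{C_1\De}\le2U_{2C_1\De}(P)\le2(2C_1)^{-\e}a\le a/6 .
\]
At most $N_{16\De}(P)\le16\De a$ lines meet $10Q$. So the term of the sum that corresponds to $Q$ is
\[
\lesssim\De^{1+\beta}a\le\frac{\De^{1+\beta+\e}a^2}{Hn}\lesssim\frac{\De^{\beta-1+\e}}{Hn}\int_Q|U_{3\De}-U_{C_1\De}|^2 .
\]
Sum over the distinct squares of side $\De$ using \eqref{highlow}, and then over $\De$.
\end{proof}

\subsection{The scales}

We begin the proof of Proposition \ref{improve}. Let $\mu$ be $(t,R)$-admissible, and take $\e_0$ much smaller than $\eta$. Each tube meets $O(1)$ dyadic $R$-squares, so we may assume that $\mu$ is carried by $[0,R)^2$. After dyadic pigeonholing and normalization, it suffices to estimate $Ef_\ZT$, where every $T\in\ZT$ meets this square and $\|f_T\|_2\sim1$.

Put $z_T=(v_T/R,-\Phi'(c_T))$, so that the axis of $T$ is $R\ell_{z_T}$. Fix $\de\sim D^2R^{-1/2}$. For dyadic $\De\in[\de,1]$, let $n_T(\De)$ be the number of points $z_{T'}$, $T'\in\ZT$, in the dyadic $\De$-square that contains $z_T$. Set
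\[
u_i=\beta+(2-2\beta)i\e,\qquad0\le i\le k:=1/\e,
\]
and let $\De_i(T)$ maximize $n_T(\De)\De^{-u_i}$. Then $\De_0(T)\ge\dots\ge\De_k(T)$. At the cost of a power of $\log R$, it suffices to estimate $Ef_{\ZT'}$ for a subfamily $\ZT'$ on which
\[
\De_i(T)=\De_i,\qquad n_i\le n_T(\De_i)<2n_i\qquad(0\le i\le k).
\]

A \emph{cell of level $i$} is a dyadic $\De_i$-square containing some $z_T$ with $T\in\ZT'$. By maximality, a dyadic square of side $\De\in[\De_i,1]$ contains at most $2(\De/\De_i)^{u_i}$ cells of level $i$. Put $\De_{-1}=1$ and $\rho_i=\De_{i-1}/\De_i$. The maximality of $\De_{i-1}$ gives
\begin{equation}\label{slopes}
\rho_i^{u_{i-1}}\le2n_{i-1}/n_i\qquad(1\le i\le k).
\end{equation}

Write $K=\De_k^{-1}$ and $n=n_k$, and let $U$ denote a cell of level $k$. Let $\ZT_U=\{T\in\ZT':z_T\in U\}$ and $f_U=f_{\ZT_U}$. Choose one tube of $\ZT_U$, with parameters $c_U,v_U,z_U$. All tubes of $\ZT_U$ lie in the strip
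\[
S_U=\{x:|\pi_{c_U}(x)-v_U|\le4R/K\}.
\]

Take $K_0\sim R^{\e^2}$ and $A=K_0^{\beta/2}$. In each dyadic $\De_{i-1}$-square, place a mass $1/2$ at the center of every cell of level $i$, and dilate by $\De_i^{-1}$. Apply Lemma \ref{select} to this measure, for the projections $z\mapsto z_1+yz_2$. We use $\si=\beta$, $u=u_i$, $r=1$ and $M=\rho_i^\beta K_0^{-2}$, with $\rho_i$ in the roles of both $K$ and $\rho$. Each cell receives a family of intervals $J$, namely $\cE\cup\cI$, with $\sum|J|^\beta\lesssim R^{-\eta}$. Fix $(x,y)$ with $0\le y<1$. Among the cells in our square whose intervals miss $y$, at most $K_0^C\rho_i^{(u_i-\beta)/2}$ contain a point $z$ with $|x-z_1-yz_2|\le4\De_i$. If $\rho_i<K_0$, the same bound holds with no intervals at all.

Let $\mathcal J_U$ consist of the intervals given to the cells that contain $U$. These have length at least $K^{-1}$, and
\begin{equation}\label{content}
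\sum_{J\in\mathcal J_U}|J|^\beta\lesssim R^{-\eta}.
\end{equation}
Multiply the bounds for the $k+1$ levels, and use \eqref{slopes} and $u_0=\beta$. For every $x\in[0,R)^2$ we obtain
\begin{equation}\label{mult}
\#\Big\{U:x\in S_U,\ x_2/R\notin\bigcup\mathcal J_U\Big\}\lesssim R^{C\e}\Big(\frac{n_0}{n}(K\De_0)^{-\beta}\Big)^{1/2}.
\end{equation}

\subsection{Bad boxes}

Fix $U$. For dyadic $r\in[K,R]$ put $w_r=\max\{K,r/K\}$. Tile the plane by the $(w_r,r,c_U)$-boxes that are dyadic in the coordinates $(\pi_{c_U}(x)-v_U,x_2)$. We select three families of \emph{bad} boxes $B$ from these tilings. All of them meet $S_U\cap\{0\le x_2<R\}$. Writing $r_B$ for the height of $B$, we show that each family satisfies
\begin{equation}\label{badsum}
\sum_Br_B^{\beta-1}\int_{3B}|Ef_U|^2\lesssim R^{\beta-\eta}\,\#\ZT_U .
\end{equation}

\smallskip\noindent\emph{First family.}
For each $J\in\mathcal J_U$, take the boxes of height $R|J|$ that meet $S_U\cap\{x_2\in RJ\}$. Then \eqref{badsum} follows from \eqref{energy} and \eqref{content}.

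\smallskip\noindent\emph{Second family.}
In the coordinates $(K(\pi_{c_U}(x)-v_U)/R,\ x_2/R)$, the axes of the tubes of $\ZT_U$ are the lines $\ell_z$ with $z=K(z_T-z_U)$. By the maximality of $\De_k$, a ball of radius $\De\ge\de K$ contains $O(n\De^{2-\beta})$ of these points. Apply Lemma \ref{heavy} at scale $\de K$, with $H=R^\e$. Its squares are boxes of our tilings, of heights $R\De_Q\ge K^2$, and we select them. They satisfy \eqref{badsum} by \eqref{energy}.

Call $x\in S_U\cap[0,R)^2$ \emph{light} if it lies in none of these boxes. The number of axes passing within horizontal distance $\de R$ of a light point is at most
\[
M_1:=R^{2\e}KR^{-1/2}n .
\]

\smallskip\noindent\emph{Third family.}
Put
\[
\Lambda^2=R^{3\e}nK^\beta R^{-(1+\beta)/2}.
\]
Select the boxes of height $K^2$ that contain a light point at which $|Ef_U|>\Lambda$. The Fourier support of $Ef_U$ lies in a rectangle dual to these boxes. Hence, for a selected box, $\Lambda^6|B|\lesssim\int_{DB}|Ef_U|^6$. By H\"older's inequality,
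\[
\int_{3B}|Ef_U|^2\lesssim\Lambda^{-4}\int_{DB}|Ef_U|^6 .
\]
The dilates $DB$ overlap $O(D^2)$ times. Suppose that a tube of $\ZT_U$ meets an $R^{1/2}$-square which intersects $DB$. Then its axis passes within $O(DR^{1/2}+DK)\le\de R$ of the light point in $B$. So Theorem \ref{dec} applies with $M=M_1$, and the left side of \eqref{badsum} is
\[
\lessapprox D^CK^{2\beta-2}\Lambda^{-4}M_1^2\,\#\ZT_U=D^CR^{\beta-2\e}\,\#\ZT_U .
\]

\subsection{Proof of Proposition \ref{improve}}

For each bad box choose a smooth bump $0\le\psi_B\le1$, equal to $1$ on $B$ and supported in $3B$. Let $P_{U,r}$ be the product of $1-\psi_B$ over the bad boxes of $U$ with height at least $r$. Then
\[
Ef_{\ZT'}=F_0+\sum_{K\le r\le R}F_r,
\]
where
\[
F_0=\sum_UP_{U,K}\,Ef_U,\qquad F_r=\sum_U(P_{U,2r}-P_{U,r})\,Ef_U .
\]

A cell $U$ contributes to $F_0(x)$, for $x\in[0,R)^2$, only if it is counted in \eqref{mult} and $|Ef_U(x)|\le\Lambda$. Hence
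\[
|F_0|^2\lesssim R^{C\e}n_0\De_0^{-\beta}R^{-(1+\beta)/2}.
\]
There are at most $\#\ZT/n_0$ cells of level $0$. The strips $S_U$ that belong to one of them have total mass $O(\De_0^{t/2}R^t)$, by admissibility. By \eqref{betafacts},
\begin{equation}\label{goodpart}
\int|F_0|^2\,d\mu\lesssim R^{\beta+C\e}\De_0^{t/2-\beta}\,\#\ZT\le R^{\beta+C\e}\,\#\ZT .
\end{equation}

The function $P_{U,2r}-P_{U,r}$ is supported in the tripled bad boxes of height $r$. Up to powers of $\log R$, it is smooth at scale $w_r$ horizontally and at scale $r$ along $S_U$. Its Fourier transform is therefore negligible outside the set
\[
|\zeta_1|\le D/w_r,\qquad|\zeta_2-\Phi'(c_U)\zeta_1|\le D/r .
\]
Since $w_rK\ge r$ and $w_r^2\ge r$, Lemma \ref{thick} applies to $F_r$, up to a negligible error. The term indexed by $U$ has frequencies with $|\xi_1-c_U|\lesssim D/K$. The terms coming from one horizontal row of cells have boundedly overlapping supports in physical space. Thus
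\[
\|F_r\|_2^2\lesssim D\sum_U\ \sum_{B\text{ bad for }U,\ r_B=r}\int_{3B}|Ef_U|^2 .
\]
Lemma \ref{thick}, the inequality $r^{b-1}\le R^{b-\beta}r^{\beta-1}$ and \eqref{badsum} give
\[
\int|F_r|^2\,d\mu\lesssim D^CR^{b-\eta}\,\#\ZT .
\]
There are $O(\log R)$ values of $r$, and $\#\ZT\lesssim\|f\|_2^2$. Together with \eqref{goodpart}, this proves the proposition. \qed

\section{\texorpdfstring{$L^q$}{Lq} estimates for admissible measures}\label{Lq}

In this section we prove Theorem \ref{core}(ii). Fix $1/2\le t<2$, and write
\[
q=q_t,\qquad s=\frac{2-t}3,\qquad\ga=1-\frac2q=\frac{2t-1}{3t}=\frac{t-s}{2t},\qquad\kappa=\frac{(t-1)_+}{2s}.
\]

\subsection{Concentration in frequency}

For $t>1$ we must keep track of how much of $Ef(x)$ comes from a set of frequencies of small $s$-dimensional content. For $g\in L^1(\ZR)$ and $h>0$, define
\[
[g]_h=\sup\sum_Iw_I\Big|\int_Ig\Big| .
\]
The supremum is over finite families of intervals $I$ with weights $w_I\ge0$ such that
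\begin{equation}\label{weights}
\sum_Iw_I|I\cap J|^s\le\min\{|J|^s,h\}\quad\text{for every interval }J .
\end{equation}
This is a translation-invariant seminorm. Put $V_hf(x)=[e(\phi_x)f]_h$. From the definition and $s\le1/2$,
\begin{equation}\label{Vbasic}
|Ef|\le V_1f,\qquad V_hf\le h\|f\|_2,\qquad V_hf_\tau(x)=K^{-1}V_{hK^s}g_\tau(L_\tau x)
\end{equation}
for $\tau\in\cD_K$.

Let $\cI$ be a finite family of disjoint intervals with $\sum_{I'\in\cI}|I'\cap J|^s\le H|J|^s$ for all $J$, where $H\ge1$. Then
\begin{equation}\label{Vpack}
[g\Id_{\bigcup\cI}]_h\le H[g]_h,\qquad\sum_{I'\in\cI}[g\Id_{I'}]_{h/\#\cI}\le H[g]_h .
\end{equation}
For the first bound, replace each test interval $I$ by the intervals $I\cap I'$, with weights $w_I/H$. For the second, take the union of test families contained in the intervals $I'$, and divide the weights by $H$. A single interval has $H=1$. Intervals that lie in one $\om\in\cD_{K_0}$ and satisfy Lemma \ref{select}(b) with $\si\le s$ have $H\lesssim(\log R)^2$.

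\begin{lemma}\label{local}
Let $Q$ be a square of side $r\ge1$ with lower left corner $x_Q$, and let $K_0\ge2$. Suppose that $g$ is supported in $[K_0^{-1},1-K_0^{-1}]$. Then there is a function $g_Q$, supported in $[0,1]$, such that on $Q$
\[
|Eg_Q-Eg|\lesssim_NK_0^{-N}\|g\|_2,\qquad V_hg_Q\lesssim_NV_hg ,
\]
where $N$ is any prescribed integer. Moreover, for $K\le r$,
\[
\|g_Q\|_2^2\lesssim_N\sum_{\tau\in\cD_K}\int_\ZR|E(g\Id_\tau)(x_Q+(y,0))|^2\Big(1+\frac{|y|}{K_0r}\Big)^{-2}dy .
\]
\end{lemma}

\begin{proof}
Translate so that $x_Q=0$. Take $\varphi\in C_c^\infty(-1,1)$ with integral $1$ and vanishing moments of orders $1,\dots,N$. Put $g_Q(\xi)=\int g(\xi-v/(K_0r))\varphi(v)\,dv$. The last claim follows from bounded overlap of supports and Plancherel's theorem.

For $x\in Q$, the function $e(\phi_x)g_Q$ is an average, against $\varphi(v)\,dv$, of translates of $\psi_ve(\phi_x)g$, where
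\[
\psi_v(\xi)=e\big(\phi_x(\xi+v/(K_0r))-\phi_x(\xi)\big).
\]
We have $\psi_0=1$ and $|\partial_v^N\psi_v|\lesssim K_0^{-N}$, so Taylor's formula gives the first claim. Also $|\psi_v'|\lesssim1$, and $\psi_v=\psi_v(0)+\int_0^1\psi_v'(a)\Id_{[a,1]}\,da$ on $[0,1]$. So the second claim follows from \eqref{Vpack} for single intervals.
\end{proof}

\subsection{Induction on scales}

\begin{proposition}\label{mass}
Let $1/\e$ be a large integer, and put $\Gamma(\rho)=(R\rho)^{10\e}$. Let $\rho\le R$, and let $\mu$ be $(t,\rho)$-admissible with $\|\mu\|\le R^2$. Suppose that every $\rho$-square has mass at most $m$. If $h,\la>0$ and
\[
|Ef|\ge\la\ge\Gamma(\rho)V_hf\qquad\mu\text{-almost everywhere},
\]
then
\begin{equation}\label{massbound}
\la^2\|\mu\|\le\Gamma(\rho)^2h^{-\kappa}m^\ga\|f\|_2^2 .
\end{equation}
\end{proposition}

\begin{proof}
Fix a large $R$ and use induction on $\rho$. Translate the strip to $0\le x_2<\rho$. By \eqref{Vbasic} we may assume $h<1$. The claim is clear if $\la\le R^{-1}\|f\|_2$ and $m\ge1$. It follows from \eqref{trivial} if $m\le R^{10\e}$, and from Theorem \ref{core}(i) if $m\ge R^{-5\e}\rho^t$. So we assume
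\begin{equation}\label{nontrivial}
R^{10\e}<m<R^{-5\e}\rho^t,\qquad\la>R^{-1}\|f\|_2 .
\end{equation}
In particular $\rho>R^{7\e}$, and the base of the induction is covered.

We record the rescaled form of the induction hypothesis. Let $\tau\in\cD_K$ with $2\le K\le\rho^{1/2}$. Let $\nu\le\mu$ satisfy the hypothesis of \eqref{rescalemeasure} with a constant $a\ge K^{-1/2}$, and give mass at most $b$ to each $(\rho/K,\rho,\xi)$-box with $\xi\in\tau$. If $|Ef_\tau|\ge\la'\ge\Gamma(\rho/K^2)V_{h'}f_\tau$ holds $\nu$-almost everywhere, then
\begin{equation}\label{IH}
\la'^2\|\nu\|\le\Gamma(\rho/K^2)^2h'^{-\kappa}a^{1-\ga}b^\ga K^{-(1-t)_+/2}\|f_\tau\|_2^2 .
\end{equation}
Indeed, by \eqref{rescale}, \eqref{rescalemeasure} and \eqref{Vbasic}, the power of $K$ is $\frac{3t}2(1-\ga)-1-s\kappa=-\frac12(1-t)_+$.

\smallskip\noindent\emph{Step 1: Choice of a scale.}
Put $u_i=t(1-i\e)$ and $\vartheta=\e^3$. Write $Q_l(x)$ for the dyadic $l$-square containing $x$. For each $x$, take the largest $i\in\{1,\dots,1/\e-1\}$ for which some dyadic $L\in[R^{\vartheta^i},\rho R^{-\e}]$ satisfies
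\[
\max\{1,\mu(Q_{\rho/L}(x))\}\ge mL^{-u_i},
\]
and choose such an $L$. The index $i=1$ always qualifies: by \eqref{nontrivial}, the right side is at most $1$ for the largest allowed $L$.

There are $O(\log R)$ pairs $(i,L)$. Fix one, and put
\[
r=\rho/L,\qquad u=u_i,\qquad\si=su/t,\qquad K_0\in[R^{\vartheta^{i+1}},2R^{\vartheta^{i+1}}).
\]
Restrict $\mu$ to the union of the squares $Q_r(x)$ for which $x$ has this pair. It suffices to prove \eqref{massbound} for the restricted measure with an extra factor $O(K_0^{-\e})$. Every dyadic $r$-square $Q$ of positive mass now satisfies
\begin{equation}\label{lower}
\max\{1,\mu(Q)\}\ge mL^{-u}.
\end{equation}
Every dyadic square $Q'$ of side $\rho/L'$, with $1\le L'\le L$, satisfies
\begin{equation}\label{upper}
\mu(Q')\le K_0^2mL'^{-u_{i+1}}\le K_0^2mL'^{2\e-u}.
\end{equation}
This is trivial if $L'<K_0$ or $u_{i+1}=0$, and otherwise it follows from the maximality of $i$. Note also that
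\begin{equation}\label{params}
K_0\le2L^{\e^3},\qquad\si\le s,\qquad\si\le u\le t\le2-\si,\qquad u\ga=\tfrac{u-\si}2 .
\end{equation}

\smallskip\noindent\emph{Step 2: Three cases.}
Put $K_1=\min\{r,L\}\le\rho^{1/2}$. We apply Lemma \ref{select} to multiples of $\mu$ in three ways, always with $\si$, $K_0$ and $A=K_0^\e$.
\begin{enumerate}
\item[(1)] With exponent $u$ on the scales $[r,\rho]$, using \eqref{upper}, and with $(K_1,L^{-\e}K_1^\si)$ in place of $(K,M)$.
\item[(2)] With exponent $t$ on the scales $[1,\rho]$, and with parameters $(K,M(\log R)^{-3})$, for all dyadic $K\in[K_0,K_1]$ and $M\in[1,K]$.
\item[(3)] With exponent $u$ on the scales $[\rho/K,\rho]$, using \eqref{upper}, and with the same parameters as in (2).
\end{enumerate}
Let $\cE(x)$ be the union of all the resulting exceptional families, together with the first and last intervals of $\cD_{K_0}$. Then $\#\cE(x)\le K_0^{2\e}$. Let $\cI(x)$ be the family given by (1). By \eqref{bn}, for almost every $x$ there is $\om\in\cD_{K_0}$ for which one of the following holds:
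\begin{enumerate}
\item[(A)] $|Ef_\om(x)|\ge\la K_0^{-2\e}/2$;
\item[(B)] $\om\notin\cE(x)$ and $|E(f\Id_{\om\setminus\bigcup\cI(x)})(x)|\ge\la/(4K_0)$;
\item[(C)] $\om\notin\cE(x)$ and $\sum_{J\in\cI(x),\,J\subset\om}|Ef_J(x)|\ge\la/(4K_0)$.
\end{enumerate}
For the points in case (A), apply \eqref{IH} with $\tau=\om$, $a=1$, $b\sim m$ and $h'=h$, and sum over $\om$. We lose $O(K_0^{4\e})$ and gain $K_0^{-40\e}$ from $\Gamma^2$, as required.

\smallskip\noindent\emph{Step 3: Case (B).}
Fix $\om$, at the cost of a factor $K_0$, and let $X_B$ be the corresponding set of points. For a dyadic $r$-square $Q$ meeting $X_B$, the set $G_Q=\om\setminus\bigcup\cI(x)$ does not depend on $x\in Q$. Let $g_Q$ be given by Lemma \ref{local} for $g=f\Id_{G_Q}$, with $N$ large. By \eqref{nontrivial} and \eqref{Vpack}, on $X_B\cap Q$ we have $|Eg_Q|\ge\la/(8K_0)$ and $V_hg_Q\le K_0V_hf$. Since $L^{10\e}\ge8K_0^2$, the induction hypothesis applies in $Q$. When $\mu(Q)\le1$ we use $|Eg_Q|\le\|g_Q\|_2$ instead. In both cases, \eqref{lower} gives
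\begin{equation}\label{eachQ}
\la^2\mu(X_B\cap Q)\lesssim K_0^2\,\Gamma(r)^2h^{-\kappa}(mL^{-u})^{\ga-1}\mu(Q)\|g_Q\|_2^2 .
\end{equation}
We claim that
\begin{equation}\label{sumQ}
\sum_Q\mu(Q)\|g_Q\|_2^2\le K_0^CL^{3\e}mL^{-(u+\si)/2}\|f\|_2^2 .
\end{equation}
Since $(u+\si)/2=u(1-\ga)$, this and \eqref{eachQ} give \eqref{massbound} with the extra factor $K_0^CL^{-17\e}$. That is enough, by \eqref{params}.

To prove the claim, let $K=r$ if $r\le\rho^{1/2}$, and otherwise let $K$ be the least dyadic number with $K^2\ge\rho$. Then $K_1\le K\le r$. For $\tau\in\cD_K$, let $\nu_\tau$ be the sum, over the squares with $\tau\subset G_Q$, of $\mu(Q)$ times length measure on the bottom edge of $Q$. By Lemma \ref{local}, the left side of \eqref{sumQ} is at most $O(K_0)$ times an average of sums $\sum_\tau\int|Ef_\tau|^2\,d\nu_\tau$, in which the measures are translated horizontally. The bounds below are invariant under translation.

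By application (1), in a $(w,l,\xi)$-box with $\xi\in\tau$, $w\ge r$ and $K_1w\le l\le\rho$, the squares with $\tau\subset G_Q$ have mass at most $a_1(wl)^{u/2}$, where
\[
a_1=K_0^CL^{3\e}m\rho^{-u}K_1^{-\si/2}.
\]
Suppose first that $r\le\rho^{1/2}$, so $K=K_1=r$. Then $\nu_\tau$ satisfies the hypothesis of \eqref{rescalemeasure} with exponent $u$ and constant $O(ra_1)$. Apply Theorem \ref{core}(i) with $u$ in place of $t$. Since $(2u-1)_+/3\le u\ga$, we get
\[
\int|Ef_\tau|^2\,d\nu_\tau\lessapprox a_1r^{3u/2}(\rho/r^2)^{(u-\si)/2}\|f_\tau\|_2^2 .
\]
Suppose next that $r>\rho^{1/2}$, so $K_1=L$. A $(K,K^2,\xi)$-box with $\xi\in\tau$ meets each edge in length at most $K$. The squares that it meets lie in $O(1)$ many $(r,\rho,\xi)$-boxes. So its $\nu_\tau$-mass is $O(Ka_1(r\rho)^{u/2})$, and \eqref{rescale} and \eqref{trivial} give
\[
\int|Ef_\tau|^2\,d\nu_\tau\lesssim a_1(r\rho)^{u/2}\|f_\tau\|_2^2 .
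\]
In both cases the coefficient equals $K_0^CL^{3\e}mL^{-(u+\si)/2}$. This proves \eqref{sumQ}.

\smallskip\noindent\emph{Step 4: Case (C).}
By pigeonholing, there are dyadic numbers $K,M$ and a set $\Theta_x$ of $M$ intervals of $\cI(x)\cap\cD_K$, all in $\om$, such that
\[
|Ef_\tau(x)|\ge\la':=\frac{\la}{K_0^2M}\qquad(\tau\in\Theta_x).
\]
Fix $K$ and $M$, at the cost of $O((\log R)^2)$, and let $X_C$ be the corresponding set of points. Lemma \ref{select}(b) for application (1) shows that $K\ge L^\e$. It also shows that a dyadic interval $J\subset\om$ contains $O((\log R)^2(K|J|)^\si)$ members of $\Theta_x$. In particular $M\lessapprox K^\si$. Now use Lemma \ref{select}(b) for applications (2) and (3). It shows that all but $O(M/\log R)$ members of $\Theta_x$ are good at $x$ for both of them. By \eqref{Vpack}, all but $M/4$ members satisfy
\[
V_{h/M}f_\tau(x)\le K_0M^{-1}V_hf(x)\le\la'/\Gamma(\rho/K^2).
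\]
Here we used $K^{20\e}\ge K_0^3$. We retain the members with both properties. There are at least $M/2$ of them.

Let $\mu_\tau$ be the restriction of $\mu$ to the points of $X_C$ that retain $\tau$. By Lemma \ref{select}(c), the bound \eqref{IH} applies to $\mu_\tau$ with
\[
h'=h/M,\qquad a=K_0^CM^{-1/2},\qquad b=K_0^CK^{2\e}mM^{-1/2}K^{-u/2}.
\]
Since $M\mu(X_C)\le2\sum_\tau\|\mu_\tau\|$, we obtain
\[
\la^2\mu(X_C)\le K_0^CK^{2\e}\,\Gamma(\rho/K^2)^2h^{-\kappa}m^\ga\|f\|_2^2\cdot M^{\frac12+\kappa}K^{-\frac{\ga u}2-\frac{(1-t)_+}2}.
\]
The last factor is $\lessapprox1$, because $M\lessapprox K^\si$ and
\[
\si\Big(\frac12+\kappa\Big)-\frac{\ga u}2=\frac ut\cdot\frac{s-t\ga+(t-1)_+}2=\frac ut\cdot\frac{(1-t)_+}2 .
\]
So \eqref{massbound} holds with the extra factor $K_0^CK^{-38\e}$. Since $K\ge L^\e$, this closes the induction.
\end{proof}

\subsection{Proof of Theorem \ref{core}(ii)}

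Suppose first that $t\le1$, so that $\kappa=0$. Apply Proposition \ref{mass} to the restriction of $\mu$ to $\{|Ef|\ge\la\}$, with $m$ equal to its mass. By \eqref{Vbasic}, the condition on $V_hf$ holds for small $h$. We get $\la^q\mu\{|Ef|\ge\la\}\lessapprox\|f\|_2^q$. Summing over dyadic $\la$ between $R^{-1}\|f\|_2$ and $\|f\|_2$ finishes this case.

Now let $1<t<2$ and $p=4/(3-t)$. Then $2\le p\le q$, and
\begin{equation}\label{ident}
\frac2p=1-s\kappa,\qquad\frac qp=q-\frac{3t}2=1+s\Big(q-\frac32\Big).
\end{equation}
Since $t\ge1$, a $(t,\rho)$-admissible measure is $(t,\rho')$-admissible for all $\rho'\ge\rho$. Let $\cK(\rho)$ be the best constant in $\int|Ef|^q\,d\mu\le\cK(\rho)\|f\|_p^q$ for the measures in the theorem. It is nondecreasing, and $\cK(\rho)\lesssim\rho^2$ by \eqref{trivial}. Take $K_0\sim R^{\e^2}$ and $A=R^{\e^3}$. As in Lemma \ref{transfer}, it suffices to prove that
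\begin{equation}\label{recursion}
\cK(\rho)\lessapprox R^{C\e}+A^q\cK(\rho/K_0^2)\qquad(K_0^2\le\rho\le R).
\end{equation}

If $\|f\|_p=1$, the parts of $f$ where $|f|\le R^{-10}$ or $|f|\ge R^{10}$ have $L^1$ norm at most $R^{-10}$. So, after dyadic pigeonholing and normalization, we may assume that $\frac12\Id_F\le|f|\le\Id_F$ for a set $F$, and that $|Ef|\ge\la\ge R^{-12}$ almost everywhere. We must bound $\la^q\|\mu\|\,|F|^{-q/p}$ by the right side of \eqref{recursion}. Put
\[
h=R^{-\e}|F|^s .
\]
Apply Lemma \ref{select} with $u=t$ and $\si=s$ on the scales $[1,R^{100}]$, for all dyadic $K\in[K_0,R^{50}]$ and $M\in[R^{-50},K]$. Let $\cE(x)$ be the union of the exceptional families, so that $\#\cE(x)\lessapprox A$. By \eqref{bn}, there are three cases.

\smallskip\noindent\emph{Case 1: $|Ef_\om(x)|\gtrapprox\la/A$ for some $\om$.}
By \eqref{rescale}, \eqref{rescalemeasure} and \eqref{ident}, we have $\int|Ef_\om|^q\,d\mu\le\cK(\rho/K_0^2)\|f_\om\|_p^q$. Summing over $\om$ gives the second term of \eqref{recursion}.

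\smallskip\noindent\emph{Case 2: $|Ef_\om(x)|\ge\la/(2K_0)$ and $V_hf_\om(x)\le\la/K_0^2$ for some $\om$.}
Apply Proposition \ref{mass} to each $f_\om$, with $\e^3$ in place of $\e$. The set $X_2$ of these points satisfies
\[
\la^q\mu(X_2)\le K_0^C(h^{-\kappa}|F|)^{q/2}\le R^{C\e}|F|^{q/p}.
\]

\smallskip\noindent\emph{Case 3: $V_hf_\om(x)>\la/K_0^2$ for some $\om\notin\cE(x)$.}
Take a test family in $\om$ that shows this. Split each of its intervals into maximal dyadic intervals, at most two of each length. Let $w_\tau$ be the total weight received by the dyadic interval $\tau$. By \eqref{weights},
\begin{equation}\label{wtau}
\sum_{\tau\in\cD_K,\,\tau\subset J}w_\tau\le2K^s\min\{|J|^s,h\}.
\end{equation}
Since $|Ef_\tau|\le|\tau|$, the scales $K>R^{50}$ contribute $O(R^{-25})$. By pigeonholing, there are dyadic numbers $K\le R^{50}$ and $M\in[R^{-50},2hK^s]$ such that the intervals $\tau\in\cD_K$ with $|Ef_\tau(x)|\ge\la/(K_0^3M)$ have total weight at least $M$. By \eqref{wtau} and Lemma \ref{select}(b), those that are not good at $x$ have weight at most $M/4$. Since $w_\tau\le2$, at least $M/4$ of these intervals are good.

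Fix $K$ and $M$, and let $X_3$ be the corresponding set of points. Let $\mu_\tau$ be the restriction of $\mu$ to the set where $\tau$ is good. Lemma \ref{select}(c), rescaling and the inequality $\|g_\tau\|_p\le\|g_\tau\|_q$ give
\[
\int|Ef_\tau|^q\,d\mu_\tau\le K_0^CM^{-1/2}K^{3t/2-q+1}\cK(\rho/K_0^2)\|f_\tau\|_q^q .
\]
Sum over $\tau$ and use \eqref{ident}. Since $MK^{-s}\le2h$, we obtain
\[
\la^q\mu(X_3)\le K_0^C(MK^{-s})^{q-3/2}\cK(\rho/K_0^2)|F|\lesssim K_0^CR^{-\e}\cK(\rho/K_0^2)|F|^{q/p}.
\]
As $K_0^C\le R^\e$ for small $\e$, this proves \eqref{recursion}. \qed

\section{\texorpdfstring{$L^p$}{Lp}-means of Fourier transforms of fractal measures}\label{decaysec}

\begin{proof}[Proof of the estimate in Theorem \ref{decay}]
Since $d_t(p)$ is continuous in $t$, we may assume $t<2$. Let $\nu$ be $R^t$ times the image of $\mu$ under $x\mapsto Rx$. Then $\|\nu\|=R^t$ and $\nu(B_l(x))\lesssim l^t$, so Lemma \ref{transfer} applies to $\nu$, up to constants. By duality and H\"older's inequality, for any $q\ge1$,
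\begin{equation}\label{dual}
\|\widehat\mu(R\,\cdot)\|_{L^p(S)}\le R^{-t/q}\sup_{\|f\|_{p'}=1}\|E_Sf\|_{L^q(\nu)} .
\end{equation}
If $t\le1$, take $q=\max\{q_t,2tp\}$. The proof of Theorem \ref{main} shows that the supremum is $\lessapprox1$, and $t/q=d_t(p)$.

If $t>1$, then $p_t\le q_t$ and $q_t>3$. For admissible measures, interpolate between the $L^2\to L^2$ and $L^{q_t}\to L^{q_t}$ bounds of Theorem \ref{core}. This gives \eqref{generic} with $p=q=3$ and $b=(t-1)/2$. Theorem \ref{core}(i) also gives \eqref{generic} with $p=q=2$ and $b=t/2$. Lemma \ref{transfer}(b) applies in both cases, so
\[
\int|E_Sf|^3\,d\nu\lessapprox R^{(t-1)/2}\|f\|_3^3,\qquad\int|E_Sf|^2\,d\nu\lessapprox R^{t/2}\|f\|_2^2 .
\]
By \eqref{dual}, the first bound gives the rate $(t+1)/6$ for $p\le3/2$. The second gives Wolff's rate $t/4$ for $p=2$. H\"older's inequality gives the remaining values of $p$.
\end{proof}

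\section{Further discussions}\label{examples}

We now prove the sharpness statements in Theorems \ref{main} and \ref{decay}. Let $t>0$. For Theorem \ref{decay} we use the following observation. Suppose that $|Ef|\gtrsim\la$ on a Katz--Tao $t$-set $X$ with $|X|\sim R^t$. Restrict to a fixed fraction of $X$ on which the argument of $Ef$ varies by at most $1$, and rescale normalized Lebesgue measure on that subset. This gives a measure as in Theorem \ref{decay} with $\|\widehat\mu(R\,\cdot)\|_{L^p(S)}\gtrsim\la/\|f\|_{p'}$.

\smallskip\noindent\emph{Knapp examples.}
These are standard, and they work for every curve. If $f$ is a smooth bump on an interval of length $K^{-1}$, then $|Ef|\gtrsim K^{-1}$ on a box of dimensions about $K\times K^2$. This box contains a Katz--Tao $t$-set of about $K^{m_t}$ balls. For $t\le1$, take $K^{2t}$ equally spaced balls on the axis. For $t\ge1$, take $K^{t-1}$ equally spaced lines parallel to the axis. Hence $q\ge m_tp'$ is necessary.

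Next add $K$ such bumps with disjoint supports, modulated so that their boxes are a large power of $K$ apart. Then $|f|\le1$, and we see that $q\ge m_t+1$ is necessary. For $t\in\{1,2\}$ this is the condition $q\ge q_t$.

Finally take $K=R^{1/2}$ and $J\sim R^{(t-1)_+/2}$ consecutive bumps. Translate their boxes horizontally by multiples of $CR/J$, in the order that makes them diverge in the upper half-plane. We get a Katz--Tao $t$-set with $|X|\sim R^t$ on which $|Ef|\gtrsim R^{-1/2}$, while $\|f\|_{p'}\sim(J/K)^{1/p'}$. So the second term in $d_t(p)$ cannot be increased. That term is the smaller one when $p\ge\max\{\frac32,\frac3{t+1}\}$.

\smallskip\noindent\emph{Point sources.}
Let $\chi\ge0$ be a smooth cutoff, and put
\begin{equation}\label{sources}
f(\xi)=\chi(\xi)\sum_{j=1}^Mc_je(-jY\xi).
\end{equation}
If $c_j=1$ and $Y\ge1$, then $\|f\|_p\lesssim M^{1/p'}\log M$. If $c_j=e(j^2/M)$, then $\|f\|_\infty\lesssim M^{1/2}$, by van der Corput's second derivative test. Take $Y=M^{1/t}$ and $R\sim MY$. In both cases $|Ef|\gtrsim1$ near the $M$ points $(jY,0)$, which are the centers of a Katz--Tao $t$-set. So $q\ge p'$ and $q\ge2$ are necessary for every curve.

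\smallskip\noindent\emph{The exponent $q_t$.}
Let $\Phi(\xi)=\xi^2$ on $[-1,1]$, and let $1/2<t\le2$. We use a pseudo-conformal image of the lattice example of Barcel\'o, Bennett, Carbery, Ruiz and Vilela \cite{BBCRV}. The transformation makes the example work even for $p=\infty$. In \eqref{sources} take $\chi=1$ on $[-1/2,1/2]$, and
\[
c_j=e(j^2/M),\qquad M\sim R^{(2-t)/3},\qquad Y=cR/M,
\]
with $c$ a small constant. For $|x_1|\le R/20$ and $R/4\le x_2\le R/2$, stationary phase gives
\[
|Ef(x)|=(2x_2)^{-1/2}\Big|\sum_{j=1}^Me\Big(j\frac{Yx_1}{2x_2}+j^2\Big(\frac1M-\frac{Y^2}{4x_2}\Big)\Big)\Big|+O(R^{-10}).
\]
Let $X$ be the union of the unit balls centered at the points where the coefficients of $j$ and $j^2$ are both integers. On these balls all phases are within $O(c)$ of integers. The centers lie on horizontal lines about $M^2$ apart, with spacing about $M$ on each line. Thus $|X|\sim R^2/M^3\sim R^t$. A ball of radius $r\in[1,R]$ contains $O((1+r/M)(1+r/M^2))=O(r^t)$ centers. On $X$,
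\[
|Ef|\gtrsim MR^{-1/2}\gtrsim R^{-(t+1)/6}\|f\|_\infty .
\]
So $q\ge q_t$ is necessary for every $p$, and the rate $(t+1)/6$ in Theorem \ref{decay} cannot be exceeded. Letting $t$ decrease to $1/2$ gives the latter statement at $t=1/2$ as well. This completes the proofs of Theorems \ref{main} and \ref{decay}.

\smallskip
Our last example shows that \eqref{broadX} does not extend to all $t<2$.

\begin{proposition}
For the parabola and $3/2<t<2$, the estimate \eqref{broadX} is false.
\end{proposition}

\begin{proof}
Here $s=(2-t)/3<1/6$. Fix a large integer $n$. For a large integer $K$ put $N=K^{15n}$, $R=N^{5n}$ and $a_i=s\lfloor i/n\rfloor$. With integer digits $c_i$ and $z_j$, define
\begin{align*}
\Xi&=\Big\{K^{-1}\sum_{0\le i<5n}c_iN^{-i}:0\le c_i<KN^{a_i}\Big\},\\
Z&=\Big\{K^2\sum_{0\le j<5n}z_jN^j:0\le z_j\le K^{-3}N^{1-a_{j+1}}\Big\}.
\end{align*}
We have $a_i+a_{i'}\le a_{i+i'}$, and $i-a_i$ is increasing. So for $z\in Z$ and $\xi\in\Xi$, every term in the expansions of $z\xi$ and $z\xi^2$ is an integer or is at most $K^{-1}$. Also $z\lesssim R/K$.

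Let $f$ be the indicator function of $\Xi+[0,R^{-1}]$. Each of the $K$ intervals $\om=[c_0/K,(c_0+1)/K)$ contains $\#\Xi/K$ points of $\Xi$, and $\#\Xi\ge K^2R^{2s}$. Hence, on the unit balls centered at $Z\times Z$,
\[
|Ef_\om|\gtrsim\frac{\#\Xi}{KR}\ge R^{s-1/2}\|f\|_2\qquad\text{for every such }\om .
\]
Counting digits gives $\#Z\ge N^{-2}R^{1-2s}$. For $0\le y\le5$, a ball of radius $r=R^{y/5}$ contains at most
\[
N^CR^{\frac15\int_0^y(2-2s\lfloor v\rfloor)\,dv}\le N^CR^{4s/5}r^t
\]
points of $Z\times Z$. The extraction used to prove \eqref{rowslower} now gives a Katz--Tao $t$-set $X$, centered in $Z\times Z$, with $|X|\ge N^{-C}R^{2-24s/5}$. With $A=K$, the estimate \eqref{broadX} would imply $R^{(s-1/2)q_t}|X|\lessapprox K^C$. But $q_t=2(2-3s)/(1-s)$, so the left side is at least
\[
N^{-C}R^{\frac{s(1-6s)}{5(1-s)}} .
\]
This is a contradiction when $n$ is large.
\end{proof}

Two questions are left open. We have not determined the best power of $|X|$ in the broad $L^2$ estimate for $1<t<2$. Also, the example for $q_t$ uses the arithmetic of the parabola. For the circle we do not know whether $q\ge q_t$ is necessary when $t\in(1/2,2)\setminus\{1\}$, or whether Theorem \ref{decay} is sharp for small $p$.

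\begin{thebibliography}{99}

\bibitem{BBCRV}
J.~A. Barcel\'o, J.~M. Bennett, A.~Carbery, A.~Ruiz, and M.~C. Vilela.
\newblock Some special solutions of the Schr\"odinger equation.
\newblock {\em Indiana Univ. Math. J.}, 56(4):1581--1593, 2007.

\bibitem{Bourgain}
J.~Bourgain.
\newblock Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I.
\newblock {\em Geom. Funct. Anal.}, 3(2):107--156, 1993.

\bibitem{BG}
J.~Bourgain and L.~Guth.
\newblock Bounds on oscillatory integral operators based on multilinear estimates.
\newblock {\em Geom. Funct. Anal.}, 21(6):1239--1295, 2011.

\bibitem{CGL}
Z.~Cao, F.~Guo, and J.~Li.
\newblock $L^p$ decay estimates for circular means of fractal measures in $\mathbb R^2$.
\newblock arXiv:2609.20108, 2026.

\bibitem{CGLW}
Z.~Cao, F.~Guo, J.~Li, and X.~Wang.
\newblock A weighted restriction estimate in $\mathbb R^2$.
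\newblock arXiv:2609.12587, 2026.

\bibitem{DO}
C.~Demeter and W.~O'Regan.
\newblock Three-ends Furstenberg estimates and approximate rectangles.
\newblock arXiv:2611.17293, 2026.

\bibitem{DW}
C.~Demeter and H.~Wang.
\newblock Szemer\'edi--Trotter bounds for tubes and applications.
\newblock arXiv:2406.06884, 2024.

\bibitem{GLW}
S.~Gan, B.~Liu, and S.~Wu.
\newblock Lebesgue measure of distance sets and $L^2$ ball inflation.
\newblock arXiv:2610.05015, 2026.

\bibitem{GIOW}
L.~Guth, A.~Iosevich, Y.~Ou, and H.~Wang.
\newblock On Falconer's distance set problem in the plane.
\newblock {\em Invent. Math.}, 219(3):779--830, 2020.

\bibitem{GSW}
L.~Guth, N.~Solomon, and H.~Wang.
\newblock Incidence estimates for well spaced tubes.
\newblock {\em Geom. Funct. Anal.}, 29(6):1844--1863, 2019.

\bibitem{OS}
T.~Orponen and P.~Shmerkin.
\newblock Projections, Furstenberg sets, and the $ABC$ sum-product problem.
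\newblock arXiv:2301.10199, 2023.

\bibitem{RW}
K.~Ren and H.~Wang.
\newblock Furstenberg sets estimate in the plane.
\newblock arXiv:2308.08819, 2023.

\bibitem{Shayya}
B.~Shayya.
\newblock Fourier restriction in low fractal dimensions.
\newblock {\em Proc. Edinb. Math. Soc.}, 64(2):373--407, 2021.

\bibitem{WW}
H.~Wang and S.~Wu.
\newblock Two-ends Furstenberg estimates in the plane.
\newblock {\em Math. Ann.}, 395(4), Paper No.~91, 2026. arXiv:2509.21869.

\bibitem{Wolff}
T.~Wolff.
\newblock Decay of circular means of Fourier transforms of measures.
\newblock {\em Int. Math. Res. Not.}, 1999(10):547--567, 1999.

\bibitem{Wu}
S.~Wu.
\newblock Weighted $L^2$ estimates with applications to $L^p$ problems.
\newblock arXiv:2506.02650, 2025.

\bibitem{ZZ}
Yingyu Zhao and Yunhao Zhao.
\newblock An improved weighted broad $L^2$ estimate in $\mathbb R^2$.
\newblock arXiv:2611.21374, 2026.

\bibitem{Zygmund}
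A.~Zygmund.
\newblock On Fourier coefficients and transforms of functions of two variables.
\newblock {\em Studia Math.}, 50:189--201, 1974.

\end{thebibliography}
\end{document}
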